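\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{enumitem}
\usepackage{booktabs}
\usepackage{parskip}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mG}{\mathcal{G}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Aut}{Aut}
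\DeclareMathOperator{\PU}{PU}

\title[Tight frames and ball quotients]{Tight frames and ball quotients birational to abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the smooth finite-volume quotients of the complex two-ball that are birational to an abelian or a bielliptic surface.
All of them come from two periodic line arrangements in \(\C^2\), the ones behind the examples of Hirzebruch and of Holzapfel.
It follows that the lattice is always arithmetic, and is commensurable with the Picard modular group of \(\Q(\sqrt{-3})\) or of \(\Q(\sqrt{-1})\).
It also follows that an abelian surface is birational to such a quotient exactly when it is isogenous to the square of an elliptic curve with complex multiplication by one of these two fields.
The proof carries a frame-potential identity of de~Borbon, Panov and Veselov over from hyperplanes to elliptic curves, and combines it with a second constraint obtained from Green functions.
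\end{abstract}

\maketitle

\section{Introduction}

In 1984 Hirzebruch \cite{hirzebruch} found a remarkably simple complex hyperbolic surface. One takes four elliptic curves through the origin of the square of the equianharmonic elliptic curve, blows up the origin, and removes the four curves. The result is a quotient of the unit ball \(\B^2\subset\C^2\). Holzapfel \cite{holzapfel86} showed that it is a Picard modular surface over the Eisenstein integers.

Holzapfel \cite{holzapfel04} later took up the general problem of finding the ball quotients that are birational to abelian surfaces. He reduced it to a problem about arrangements of elliptic curves: the average multiplicity of the intersection points is at most \(4\), and ball quotients correspond to equality. He proved that the abelian surface must be isogenous to the square of an elliptic curve, and he found a second example, over the Gaussian integers. Roulleau \cite{roulleau} met the same extremal arrangements in connection with bounded negativity.

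Di~Cerbo and Stover constructed ball quotients birational to bielliptic surfaces in both commensurability classes \cite{ds17,ds19}. Their results on punctured spheres \cite{ds19} imply that every intersection point of an extremal arrangement is a quadruple point. They also classified the smooth toroidal compactifications of Euler number one, and showed that these are arithmetic \cite{ds18}.

To our knowledge, three questions have remained open for arbitrary Euler number. Which elliptic curves can occur? Must the lattice be arithmetic? Are there extremal arrangements essentially different from the two known ones? The second question is a real one, since for lattices with torsion Deraux \cite{deraux} has obtained non-arithmetic examples from elliptic curves in an abelian surface. In this paper we answer all three.

Our starting point is the work of de~Borbon, Panov and Veselov \cite{bpv} on \(\vee\)-systems, which builds on \cite{dbp-hirzebruch}. They arrange the normals of a hyperplane arrangement into a tight frame, and write the Hirzebruch quadratic form as minus a sum of squares by comparing global and local frame potentials. A numerical equality then forces the normals to form a tight frame at each intersection of codimension two. We prove an identity of this kind for elliptic curves in an abelian surface. It shows that the four normals at each point of an extremal arrangement form a tight frame.

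This does not yet restrict their cross-ratio. To do so we add up the Green functions of the curves with vector coefficients. The tight frame condition cancels all the poles, and the resulting identity leaves only the harmonic and the equianharmonic cross-ratios.

\subsection{Main results}

By a \emph{ball quotient} we mean a surface \(Y=\B^2/\Gamma\), where \(\Gamma\subset\PU(2,1)\) is a torsion-free lattice. We do not assume that \(\Gamma\) is neat.

Put \(\zeta=e^{\pi i/3}\) and \(\varpi=1+i\), and let \((z,w)\) be coordinates on \(\C^2\). The \emph{Eisenstein arrangement} \(\mE\) consists of the lines
\[
z=c,\qquad w=c,\qquad w-z=c,\qquad w-\zeta z=c\qquad\quad (c\in\Z[\zeta]).
\]
The \emph{Gaussian arrangement} \(\mG\) consists of the lines
\[
w-i^kz=c\quad (c\in\Z[i],\ k\in\Z/4),\qquad\quad 2z=c,\quad 2w=c\quad (c\in\Z[i]\setminus\varpi\Z[i]).
\]
For \(\mA\in\{\mE,\mG\}\), let \(U_{\mA}\) be obtained from \(\C^2\) by blowing up the intersection points of \(\mA\) and deleting the strict transforms of the lines. Let \(\Aut(\mA)\) be the group of complex affine transformations that preserve \(\mA\).

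Our main result is the following classification.

\begin{theorem}\label{thm:main}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let \(Y\) be a ball quotient birational to an abelian or a bielliptic surface. Then \(Y\cong U_{\mA}/G\), where \(\mA\in\{\mE,\mG\}\) and \(G\) is a torsion-free subgroup of finite index in \(\Aut(\mA)\).
\item Conversely, every such surface \(U_{\mA}/G\) is a ball quotient. Its minimal model is \(\C^2/G\), which is abelian if \(G\) consists of translations and bielliptic otherwise.
\item The surface \(Y\) determines \(\mA\) and the conjugacy class of \(G\) in \(\Aut(\mA)\).
\end{enumerate}
\end{theorem}

Thus we obtain all the ball quotients of Kodaira dimension zero and positive irregularity. In particular, there are no non-arithmetic ones.

\begin{corollary}\label{cor:arithmetic}
If the ball quotient \(\B^2/\Gamma\) is birational to an abelian or a bielliptic surface, then \(\Gamma\) is arithmetic. Up to conjugation it is commensurable with \(\PU(2,1;\Z[\zeta])\) or with \(\PU(2,1;\Z[i])\).
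\end{corollary}

We can also say which abelian surfaces occur.

\begin{corollary}\label{cor:surfaces}
An abelian surface is birational to a ball quotient if and only if it is isogenous to \((\C/\Z[\zeta])^2\) or to \((\C/\Z[i])^2\).
\end{corollary}

These results rest on the next theorem, which does not mention the ball.

\begin{theorem}\label{thm:arrangements}
Consider finitely many elliptic curves in an abelian surface, not all parallel. Suppose that the average multiplicity of their intersection points is at least \(4\). Then their preimage in the universal cover is affinely equivalent to \(\mE\) or to \(\mG\).
\end{theorem}

\subsection{Outline of the paper}

Sections~\ref{sec:elliptic} and~\ref{sec:ball} fix notation for elliptic arrangements and collect what we need about ball quotients.

Sections~\ref{sec:frames} and~\ref{sec:green} contain the two identities on which everything depends: the sum-of-squares identity of Proposition~\ref{prop:sos}, and the logarithmic identity of Proposition~\ref{prop:log}.

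In Section~\ref{sec:two} we use them to prove Theorem~\ref{thm:arrangements}. Section~\ref{sec:main} deduces Theorem~\ref{thm:main}, and Section~\ref{sec:corollaries} the two corollaries. Appendix~\ref{app:table} lists the numerical invariants of the surfaces.

\section{Elliptic arrangements}\label{sec:elliptic}

This section introduces the arrangements we study and describes the symmetries of the two models.

Let \(A=V/\Lambda\) be an abelian surface, with \(V\cong\C^2\). An elliptic curve in \(A\) is a translate of a one-dimensional subtorus. Two such curves are \emph{parallel} if they are translates of the same subtorus. Distinct parallel curves are disjoint. Curves that are not parallel do meet, and they meet transversally. Every elliptic curve in \(A\) has self-intersection zero.

\begin{definition}
An \emph{elliptic arrangement} is a finite set \(\{E_1,\dots,E_n\}\) of distinct elliptic curves in \(A\), not all parallel.
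\end{definition}

\begin{notation}
We write \(D=\sum_jE_j\), and \(S\) for the set of points that lie on at least two of the curves. For \(p\in S\) put
\[
I_p=\{j \mid p\in E_j\},\qquad m_p=|I_p| .
\]
\end{notation}

The set \(S\) is finite and meets every \(E_j\). Counting ordered pairs of curves gives
\begin{equation}\label{eq:Dsquare}
D^2=\sum_{p\in S}m_p(m_p-1).
\end{equation}

The preimage of \(D\) in \(V\) is a \(\Lambda\)-periodic arrangement of affine lines. We call its intersection points \emph{vertices}. Let \(\phi\) be a linear form whose kernel is one of the directions of the arrangement. Then \(\phi(\Lambda)\) is a lattice in \(\C\), and the lines in that direction are \(\{\phi=c\}\), where \(c\) runs over finitely many cosets of \(\phi(\Lambda)\). We call this set of values \(c\) the \emph{parameter set} of \(\phi\). It is infinite, closed and discrete.

\begin{lemma}\label{lem:aut}
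The translations preserving \(\mE\) and \(\mG\) form the lattices
\[
\Lambda_{\mE}=\Z[\zeta]^2,\qquad
\Lambda_{\mG}=\{(a,b)\in(\varpi^{-1}\Z[i])^2 \mid b-a\in\Z[i]\}.
\]
In both cases \(\Lambda_{\mA}\) has finite index in \(\Aut(\mA)\).
\end{lemma}

\begin{proof}
The formula for \(\Lambda_{\mE}\) is clear. For \(\mG\), the translation by \((a,b)\) preserves the families \(z=\mathrm{const}\) and \(w=\mathrm{const}\) exactly when \(a,b\in\varpi^{-1}\Z[i]\). Then \((1-i^k)a\in\Z[i]\), so the four remaining conditions \(b-i^ka\in\Z[i]\) are equivalent to each other.

The linear part of an element of \(\Aut(\mA)\) preserves \(\Lambda_{\mA}\) and permutes the directions of \(\mA\). There are at least three directions, so a linear map fixing all of them is a scalar. Only finitely many scalars preserve a lattice.
\end{proof}

\section{Ball quotients and their compactifications}\label{sec:ball}

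Here we state the known results on ball quotients that will be used in Section~\ref{sec:main}. A ball quotient is a quasi-projective surface. If it is compact then its canonical bundle is ample. In any case it receives no non-constant holomorphic map from \(\C\), by Liouville's theorem. We write \(e\) for the topological Euler number.

\begin{definition}
A smooth projective surface \(X\supset Y\) is an \emph{admissible compactification} of \(Y\) if every connected component of \(\partial X=X\setminus Y\) is either a smooth elliptic curve or a union of rational curves. We call components of the second kind \emph{rational}.
\end{definition}

\begin{proposition}\label{prop:compactification}
A non-compact ball quotient \(Y\) has an admissible compactification \(X\) with the following property. If \(\partial X\) has no rational component, then
\begin{equation}\label{eq:proportionality}
(K_X+\partial X)^2=3e(Y)>0 .
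\end{equation}
\end{proposition}

\begin{proof}
By \cite{hummel}, \(\Gamma\) has a normal subgroup \(\Gamma'\) of finite index whose parabolic elements are unipotent. The toroidal compactification \(X'\) of \(\B^2/\Gamma'\) is smooth and projective, and its boundary is a disjoint union of smooth elliptic curves \cite{amrt,mok}. It satisfies~\eqref{eq:proportionality} by the proportionality theorem \cite{mumford}; see also \cite{ds18}.

The finite group \(H=\Gamma/\Gamma'\) acts on \(X'\), and it acts freely away from the boundary. Let \(X\) be the minimal resolution of \(X'/H\). Suppose that the stabilizer of a boundary curve acts on it by translations. Then an element with a fixed point on that curve fixes it pointwise, so the image of the curve is elliptic and \(X'/H\) is smooth along it. Otherwise the image is a rational curve, and the quotient singularities on it are resolved by rational curves. Hence \(X\) is admissible.

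If only the first case occurs, then \(X=X'/H\) and \(K_{X'}+\partial X'\) is the pull-back of \(K_X+\partial X\). Both sides of~\eqref{eq:proportionality} are then divided by \(|H|\) on passing from \(X'\) to \(X\).
\end{proof}

We use the two classical examples in the following form.

\begin{theorem}[Hirzebruch \cite{hirzebruch}, Holzapfel \cite{holzapfel86,holzapfel04}]\label{thm:examples}
Let \(\mathcal O\) be \(\Z[\zeta]\) or \(\Z[i]\). There is a ball quotient birational to \((\C/\mathcal O)^2\) whose lattice is commensurable with \(\PU(2,1;\mathcal O)\).
\end{theorem}

\section{The tight frame of an elliptic arrangement}\label{sec:frames}

In this section we attach a tight frame to an elliptic arrangement and compare its frame potential with the local data at the points of \(S\). The model for the computation is \cite[Section~6]{bpv}. There the tight frame is produced by Barthe's theorem. Here it comes for free from the polarization \(D\).

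\subsection{The canonical Hermitian form}

Let \(q_j\colon A\to C_j\) be the quotient by the subtorus parallel to \(E_j\). Thus \(C_j\) is an elliptic curve and \(E_j=q_j^{-1}(c_j)\) for a point \(c_j\). The cohomology class of \(E_j\) is represented by the pull-back of the invariant area form of total area \(1\) on \(C_j\). This pull-back equals \(\frac i2\,\alpha_j\wedge\bar\alpha_j\) for some \(\alpha_j\in V^*\) whose kernel is the direction of \(E_j\).

The curves are not all parallel, so the Hermitian form
\[
|v|^2=\sum_{j=1}^n|\alpha_j(v)|^2
\]
on \(V\) is positive definite. It is the analogue of the canonical form of a \(\vee\)-system. We use it to measure lengths in \(V\), in \(V^*\) and in \(\bigwedge^2V^*\).

Let \(P_j\) be the orthogonal projection of \(V^*\) onto \(\C\alpha_j\), and put \(\mu_j=|\alpha_j|^2\). By the choice of the Hermitian form, \((\alpha_j)\) is a normalized tight frame:
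\begin{equation}\label{eq:tight}
\sum_j\mu_jP_j=\Id,\qquad\text{and hence}\qquad \sum_j\mu_j=2 .
\end{equation}

We identify the trace-free Hermitian operators on \(V^*\) with Euclidean \(\R^3\), using the inner product \(x\cdot y=\frac12\tr(xy)\). Then
\[
x_j=2P_j-\Id
\]
is a unit vector. The map \(\C\alpha_j\mapsto x_j\) is the usual identification of \(\mathbb P(V^*)\) with the round sphere. In particular, \(x_j=x_k\) if and only if \(E_j\) and \(E_k\) are parallel, and \(x_j=-x_k\) if and only if \(\alpha_j\perp\alpha_k\). We call \(x_j\) the \emph{direction vector} of \(E_j\). Put
\begin{equation}\label{eq:s}
s_{jk}=\frac{|\alpha_j\wedge\alpha_k|^2}{\mu_j\mu_k}=1-\tr(P_jP_k)=\frac{1-x_j\cdot x_k}{2}.
\end{equation}
Equation~\eqref{eq:tight} gives
\begin{equation}\label{eq:balanced}
\sum_j\mu_jx_j=0 .
\end{equation}

\begin{lemma}\label{lem:intersection}
For all \(j,k\), including \(j=k\), we have
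\[
E_j\cdot E_k=\frac{D^2}{4}\,\mu_j\mu_k\,(1-x_j\cdot x_k).
\]
\end{lemma}

\begin{proof}
The number \(E_j\cdot E_k\) is the integral over \(A\) of the product of the two invariant forms. It therefore equals \(\kappa\,|\alpha_j\wedge\alpha_k|^2=\frac{\kappa}{2}\mu_j\mu_k(1-x_j\cdot x_k)\), where \(\kappa>0\) does not depend on \(j,k\). Summing over \(j\) and \(k\), and using~\eqref{eq:tight} and~\eqref{eq:balanced}, we get \(D^2=2\kappa\).
\end{proof}

\subsection{The sum-of-squares identity}

Let \(M=\sum_j\mu_j\,x_j\otimes x_j\). This is a symmetric operator on \(\R^3\) of trace \(2\), so its trace-free part is \(M^\circ=M-\frac23\Id\). With the norm \(\|T\|^2=\tr(T^2)\), the frame potential of the direction vectors is
\begin{equation}\label{eq:potential}
\sum_{j,k}\mu_j\mu_k\,(x_j\cdot x_k)^2=\|M\|^2=\frac43+\|M^\circ\|^2 .
\end{equation}

\begin{proposition}\label{prop:sos}
Every elliptic arrangement satisfies
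\begin{equation}\label{eq:sos}
\frac13\sum_{p\in S}m_p(4-m_p)=\sum_{p\in S}\Big|\sum_{j\in I_p}x_j\Big|^2+\frac{D^2}{4}\,\|M^\circ\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
For \(j\ne k\), the number of points \(p\) with \(j,k\in I_p\) is \(E_j\cdot E_k\). Since \(E_j^2=0\), it follows that
\[
\sum_{p\in S}\Big|\sum_{j\in I_p}x_j\Big|^2=\sum_{p\in S}m_p+\sum_{j,k}(E_j\cdot E_k)\,x_j\cdot x_k .
\]
By Lemma~\ref{lem:intersection} and Equations~\eqref{eq:balanced} and~\eqref{eq:potential}, the last sum equals
\[
\frac{D^2}{4}\Big(\Big|\sum_j\mu_jx_j\Big|^2-\|M\|^2\Big)=-\frac{D^2}{3}-\frac{D^2}{4}\|M^\circ\|^2 .
\]
Finally, \(\sum_pm_p-D^2/3=\frac13\sum_pm_p(4-m_p)\) by~\eqref{eq:Dsquare}.
\end{proof}

\begin{corollary}\label{cor:equality}
Suppose that \(\sum_{p\in S}(m_p-4)\ge0\). Then:
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(m_p=4\) for all \(p\in S\);
\item \(\sum_{j\in I_p}x_j=0\) for all \(p\in S\);
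\item the vectors \(x_1,\dots,x_n\) span \(\R^3\).
\end{enumerate}
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:sos} and the hypothesis,
\[
\sum_p(m_p-4)^2=\sum_pm_p(m_p-4)-4\sum_p(m_p-4)\le0 .
\]
This proves (i), and so both sides of~\eqref{eq:sos} vanish. We obtain (ii) and \(M=\frac23\Id\), which implies (iii).
\end{proof}

Condition (ii) says that the unit normals to the curves through \(p\) form a tight frame in \(V^*\).

\begin{remark}
The inequality \(\sum_pm_p(m_p-4)\le0\) also follows from Langer's orbifold Miyaoka--Yau inequality \cite{langer} with small weights, and we claim no novelty for it. What we need from~\eqref{eq:sos} is the description of the equality case. Frame potentials of trace-free projectors have also been used by Kroeker and Lund \cite{kl} to count ordinary lines.
\end{remark}

\section{Green functions and the logarithmic condition}\label{sec:green}

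Any four distinct points of \(\mathbb P^1\) form a tight frame for a suitable Hermitian form, so Corollary~\ref{cor:equality}(ii) does not restrict the cross-ratio at a single point. We now show that when it holds at all points at once, it implies a further condition at each of them.

\subsection{The logarithmic identity}

Recall that an elliptic curve \(C\) with a marked point \(c\) has a \emph{Green function} \cite[Chapter~II]{lang}. This is a smooth function \(g\colon C\setminus\{c\}\to\R\) with the following properties.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item\label{it:G1} If \(t\) is a flat local coordinate centred at \(c\), then \(g-\log|t|^2\) is smooth near \(c\).
\item\label{it:G2} The flat Laplacian of \(g\) is constant on \(C\setminus\{c\}\).
\item\label{it:G3} The mean value of \(g\) is zero.
\end{enumerate}
Let \(g_k\) be the Green function of \((C_k,c_k)\), and put \(G_k=g_k\circ q_k\). Write \(\pr_j\) for the orthogonal projection of \(\R^3\) onto \(x_j^\perp\).

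\begin{lemma}\label{lem:vanishing}
Suppose that \(\sum_{k\in I_p}x_k=0\) for all \(p\in S\). Then for each \(j\) the \(\R^3\)-valued function
\[
F_j=\sum_{k\,\mid\,x_k\ne x_j}\pr_j(x_k)\;G_k|_{E_j}
\]
vanishes identically on \(E_j\setminus S\).
\end{lemma}

\begin{proof}
If \(x_k\ne x_j\), then \(q_k\colon E_j\to C_k\) is a finite unramified covering, and it is affine in flat coordinates. Hence \(G_k|_{E_j}\) has mean zero and has constant Laplacian away from \(E_j\cap E_k\). At each point of \(E_j\cap E_k\) it equals \(\log|t|^2\) plus a smooth function, where \(t\) is a flat coordinate on \(E_j\) centred at that point.

At \(p\in E_j\cap S\), the coefficient of \(\log|t|^2\) in \(F_j\) is therefore
\[
\sum_{k\in I_p\setminus\{j\}}\pr_j(x_k)=-\pr_j(x_j)=0 .
\]
So \(F_j\) extends smoothly to \(E_j\), with constant Laplacian. The Laplacian of a smooth function on \(E_j\) has integral zero. Thus \(F_j\) is harmonic, and hence constant. Its mean is zero, so \(F_j=0\).
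\end{proof}

\begin{proposition}\label{prop:log}
Suppose that \(\sum_{k\in I_p}x_k=0\) for all \(p\in S\). Then for each \(p\in S\) there is a vector \(\beta\in\R^3\) such that
\begin{equation}\label{eq:log}
\beta+\sum_{k\in I_p\setminus\{j\}}(\log s_{jk})\,x_k\ \in\ \R x_j\qquad\text{for every } j\in I_p .
\end{equation}
\end{proposition}

\begin{proof}
Fix \(p\). For \(k\notin I_p\) put \(\gamma_k=G_k(p)\). For \(k\in I_p\), property~\ref{it:G1} gives a number \(\gamma_k\) such that
\[
G_k(p+v)=\log\big(|\alpha_k(v)|^2/\mu_k\big)+\gamma_k+o(1)
\]
as \(v\to0\) in \(V\setminus\ker\alpha_k\). Set \(\beta=\sum_{k=1}^n\gamma_kx_k\). This vector depends only on \(p\).

Now take \(j\in I_p\) and a unit vector \(v_j\in\ker\alpha_j\). Then \(|\alpha_k(v_j)|^2/\mu_k=s_{jk}\) by~\eqref{eq:s}. So for \(k\in I_p\setminus\{j\}\),
\[
G_k(p+tv_j)=\log|t|^2+\log s_{jk}+\gamma_k+o(1)\qquad (t\to0).
\]
We substitute this into \(F_j(p+tv_j)=0\). The terms in \(\log|t|^2\) cancel, as in Lemma~\ref{lem:vanishing}. The indices \(k\) omitted from \(F_j\) have \(\pr_j(x_k)=0\), so they contribute nothing to \(\pr_j(\beta)\). Letting \(t\to0\) we obtain
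\[
\pr_j\Big(\beta+\sum_{k\in I_p\setminus\{j\}}(\log s_{jk})\,x_k\Big)=0 . \qedhere
\]
\end{proof}

\subsection{Quadruple points}

\begin{lemma}\label{lem:four}
Let \(x_1,\dots,x_4\in\R^3\) be distinct unit vectors with sum zero, and put \(s_{jk}=(1-x_j\cdot x_k)/2\). Suppose that~\eqref{eq:log} holds for some \(\beta\), with \(I_p=\{1,2,3,4\}\). Then the four vectors are the vertices of a regular tetrahedron, or of a square inscribed in a great circle.
\end{lemma}

\begin{proof}
From \(|x_1+x_4|=|x_2+x_3|\) we get \(x_2\cdot x_3=x_1\cdot x_4\). Hence
\[
(x_1+x_2)\cdot(x_1+x_3)=x_1\cdot(x_1+x_2+x_3+x_4)=0 .
\]
In the same way, the three vectors \((x_1+x_k)/2\), \(k=2,3,4\), are pairwise orthogonal. Their sum is \(x_1\). In a suitable orthonormal basis we therefore have
\[
x_1=(a,b,c),\quad x_2=(a,-b,-c),\quad x_3=(-a,b,-c),\quad x_4=(-a,-b,c),
\]
with \(a,b,c\ge0\) and \(a^2+b^2+c^2=1\). Moreover,
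\[
s_{12}=1-a^2,\qquad s_{13}=1-b^2,\qquad s_{14}=1-c^2 .
\]
These three numbers are positive, so at most one of \(a,b,c\) is zero.

The half-turns about the coordinate axes permute the \(x_j\) and preserve the inner products between them. So the set of vectors \(\beta\) satisfying~\eqref{eq:log} is an affine subspace invariant under these half-turns. Averaging over the group they generate, we may take \(\beta=0\).

Put \(\lambda_k=\log s_{1k}\) and \(\lambda=\lambda_2+\lambda_3+\lambda_4\). Condition~\eqref{eq:log} for \(j=1\) now says that
\[
\lambda_2x_2+\lambda_3x_3+\lambda_4x_4=\big(a(2\lambda_2-\lambda),\ b(2\lambda_3-\lambda),\ c(2\lambda_4-\lambda)\big)
\]
is a multiple of \((a,b,c)\). If \(a\) and \(b\) are non-zero, this gives \(\lambda_2=\lambda_3\), that is, \(a=b\). The other two pairs are treated in the same way. So the non-zero numbers among \(a,b,c\) are equal. If there are three of them we have a regular tetrahedron, and if there are two we have a square.
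\end{proof}

\section{From tight frames to the two arrangements, Theorem~\ref{thm:arrangements}}\label{sec:two}

Throughout this section we assume that \(\sum_p(m_p-4)\ge0\). We first determine the directions of the curves, and then their positions.

\subsection{The set of directions}

\begin{lemma}\label{lem:directions}
The set \(\{x_1,\dots,x_n\}\) is the vertex set of a regular tetrahedron or of a regular octahedron. In the first case, all four directions occur at every point of \(S\). In the second case, the directions at every point of \(S\) form two antipodal pairs.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:equality}, Proposition~\ref{prop:log} and Lemma~\ref{lem:four}, the direction vectors at each point of \(S\) form a regular tetrahedron or a square. Any two non-parallel curves meet. Therefore
\[
x_j\cdot x_k\in\{-\tfrac13,\,0,\,-1\}\qquad\text{whenever } x_j\ne x_k .
\]

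Suppose that some point gives a tetrahedron \(y_1,\dots,y_4\). A fifth direction vector \(y\) would satisfy \(y\cdot y_k\le0\) for all \(k\). Since the \(y_k\) sum to zero and span \(\R^3\), this forces \(y=0\), which is impossible. So there are exactly four directions, and each quadruple point uses all of them.

Otherwise every point gives a square. Then distinct direction vectors are orthogonal or antipodal. Every curve meets \(S\), so the antipode of a direction vector is again one. By Corollary~\ref{cor:equality}(iii), the direction vectors form an octahedron.
\end{proof}

We now lift the arrangement to \(V\), and use the parameter sets of Section~\ref{sec:elliptic}.

\subsection{The tetrahedral case}

\begin{lemma}\label{lem:eisenstein}
If the direction vectors form a tetrahedron, then the lifted arrangement is affinely equivalent to \(\mE\).
\end{lemma}

\begin{proof}
The vertices of a regular tetrahedron on the Riemann sphere are projectively equivalent to \(\{\infty,0,1,\zeta\}\). So we can choose affine coordinates, centred at a vertex, in which the four families are given by the forms \(z\), \(w\), \(w-z\) and \(w-\zeta z\). Let \(Z\), \(W\), \(T\) and \(T'\) be their parameter sets. All four contain \(0\), and every vertex lies on one line of each family.

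The vertices on the line \(z=0\) give \(W=T=T'\). The vertices on the line \(w=0\) give \(T=-Z\) and \(T'=-\zeta Z\). Hence \(\zeta W=W\). As \(\zeta^3=-1\), we also get \(Z=W\).

For \(a,b\in W\), the point \((a,b)\) is a vertex, so \(b-a\in T=W\). Thus \(W\) is a non-zero discrete \(\Z[\zeta]\)-submodule of \(\C\). It is generated by any of its shortest non-zero elements. After rescaling both coordinates by the same factor, \(W=\Z[\zeta]\), and the arrangement is \(\mE\).
\end{proof}

\subsection{The octahedral case}

\begin{lemma}\label{lem:gauss}
If the direction vectors form an octahedron, then the lifted arrangement is affinely equivalent to \(\mG\).
\end{lemma}

\begin{proof}
In suitable unitary coordinates, the six families are given by the forms \(z\), \(w\) and \(\phi_k=w-i^kz\), \(k\in\Z/4\). The antipodal pairs are
\[
\{z,w\},\qquad\{\phi_0,\phi_2\},\qquad\{\phi_1,\phi_3\},
\]
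and every vertex uses exactly two of these pairs. Let \(Z\), \(W\) and \(T_k\) be the parameter sets. We will use the relations
\begin{equation}\label{eq:relations}
\phi_{k+2}=2w-\phi_k=\varpi\,\phi_{k+1}-i\,\phi_k .
\end{equation}
Place the origin at the intersection of a \(\phi_0\)-line and a \(\phi_1\)-line. Then all four lines \(L_k=\{\phi_k=0\}\) belong to the arrangement.

\emph{Step 1: the vertices on \(L_k\).} On \(L_k\) we have
\[
w=i^kz,\qquad \phi_{k+2}=2w=\varpi\,\phi_{k+1}.
\]
A vertex on \(L_k\) lies on a \(w\)-line if and only if it lies on a \(z\)-line. So \(W=i^kZ\) for every \(k\), which gives
\begin{equation}\label{eq:W}
Z=W=iW .
\end{equation}
Every vertex on \(L_k\) lies on a \(\phi_{k+2}\)-line. It also lies on either a \(w\)-line or a \(\phi_{k+1}\)-line, and not on both. Hence we have a disjoint union
\begin{equation}\label{eq:recursion}
T_{k+2}=2W\ \sqcup\ \varpi\,T_{k+1}.
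\end{equation}

\emph{Step 2: the sets \(T_k\) coincide.} The non-zero elements of the four sets \(T_k\) are bounded away from \(0\), and \(|\varpi|>1\). So a non-zero number cannot lie in \(\varpi^rT_{k-r}\) for all \(r\). Iterating~\eqref{eq:recursion}, we find that every \(T_k\) is equal to
\[
T=\{0\}\cup\bigcup_{r\ge0}\varpi^r\cdot 2W .
\]
By~\eqref{eq:W} we have \(iT=T\).

\emph{Step 3: \(T\) is a group.} Let \(c,c'\in T\) and \(b\in W\). The intersection of \(\{\phi_0=c\}\) with \(\{w=b\}\) lies on a \(\phi_2\)-line, and so does its intersection with \(\{\phi_1=c'\}\). By~\eqref{eq:relations}, this means that
\[
2b-c\in T,\qquad \varpi c'-ic\in T .
\]
Since \(iT=T\), we get \(2W+T\subset T\) and \(\varpi T+T\subset T\). By~\eqref{eq:recursion}, \(T+T\subset T\).

Thus \(T\) is a non-zero discrete \(\Z[i]\)-submodule of \(\C\). After rescaling both coordinates by the same factor, \(T=\Z[i]\). Now~\eqref{eq:W} and~\eqref{eq:recursion} give \(2Z=2W=\Z[i]\setminus\varpi\Z[i]\), and the arrangement is \(\mG\).
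\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arrangements}]
The hypothesis is that \(\sum_p(m_p-4)\ge0\). The result follows from Lemmas~\ref{lem:directions},~\ref{lem:eisenstein} and~\ref{lem:gauss}.
\end{proof}

\section{From ball quotients to elliptic arrangements, Theorem~\ref{thm:main}}\label{sec:main}

We now show that a ball quotient birational to an abelian surface gives an arrangement as in Theorem~\ref{thm:arrangements}. For smooth toroidal compactifications this reduction is Holzapfel's \cite{holzapfel04}. We give it in full, together with an extra step that covers all torsion-free lattices.

\subsection{The boundary curves}

Let \(Y\) be a ball quotient birational to an abelian surface \(A\). It is not of general type, so it is not compact. For any admissible compactification \(X\), the birational map to the minimal model is a morphism \(\rho\colon X\to A\), and is a composition of blow-ups. It contracts all rational curves.

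A non-constant map from an elliptic curve to \(A\) is a homomorphism followed by a translation. So the elliptic components of \(\partial X\) are the strict transforms of distinct elliptic curves \(E_1,\dots,E_n\subset A\).

\begin{lemma}\label{lem:norational}
No admissible compactification of \(Y\) has a rational boundary component.
\end{lemma}

\begin{proof}
Suppose otherwise, and choose such a compactification \(X\) with the least Picard number. A rational component of \(\partial X\) lies in a fibre \(\rho^{-1}(p)\). Let \(R\) be the exceptional curve of the last blow-up over \(p\). It is a \((-1)\)-curve.

We claim that \(R\subset\partial X\). This is clear if \(R\) is the whole fibre. If it is not, then \(p\) was blown up earlier. After that first blow-up, the exceptional curve and the strict transforms of the \(E_j\) have normal crossings near the fibre, and later blow-ups preserve this. So \(R\) meets the other curves of the fibre and the strict transforms of the \(E_j\) in at most two points altogether. If \(R\not\subset\partial X\), then \(R\cap Y\) contains a copy of \(\C^*\). This gives a non-constant holomorphic map \(\C\to Y\), which is impossible. The claim follows.

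Now contract \(R\) to a smooth point \(o\). If \(R\) is not a whole connected component of \(\partial X\), we obtain an admissible compactification with a rational boundary component and smaller Picard number. This contradicts the choice of \(X\).

If \(R\) is a whole component, then a punctured ball around \(o\) lies in \(Y\). It is simply connected, so its inclusion in \(Y\) lifts to \(\B^2\). The lift extends over \(o\) by Hartogs' theorem, and its value at \(o\) lies in \(\B^2\) by the maximum principle. Then points tending to \(o\) converge in \(Y\), although \(o\notin Y\). This is again a contradiction.
\end{proof}

\begin{lemma}\label{lem:reduction}
Let \(X\) be the compactification of Proposition~\ref{prop:compactification}. Then \(E_1,\dots,E_n\) form an elliptic arrangement with \(m_p=4\) for all \(p\in S\), and \(X\) is the blow-up of \(A\) at \(S\).
\end{lemma}

\begin{proof}
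By Lemma~\ref{lem:norational}, \(\partial X\) is the disjoint union of the strict transforms of the \(E_j\), and~\eqref{eq:proportionality} holds. Let \(N\) be the number of blow-ups in \(\rho\). Then \(e(Y)=e(X)=N\) and \(K_X^2=-N\). By adjunction, \(K_X\cdot\partial X=-(\partial X)^2\). So~\eqref{eq:proportionality} becomes
\[
-(\partial X)^2=4N>0 .
\]

Let \(S\) be the set of intersection points of the \(E_j\), which for the moment may be empty. Every point of \(S\) is blown up, since the strict transforms are disjoint. We have \(E_j^2=0\), and a blow-up lowers by one the self-intersection of each curve through its centre. The blow-up of \(p\in S\) thus contributes \(m_p\) to \(-(\partial X)^2\). Each of the other \(N-|S|\) blow-ups contributes at most \(1\), because the curves are pairwise transversal. Hence
\begin{equation}\label{eq:count}
\sum_{p\in S}(m_p-4)\ \ge\ 3(N-|S|)\ \ge\ 0 .
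\end{equation}
Since \(N>0\), the set \(S\) is not empty, so the curves are not all parallel. Corollary~\ref{cor:equality} gives \(m_p=4\) for all \(p\). Then~\eqref{eq:count} gives \(N=|S|\).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of \textup{(i)}]
Suppose first that \(Y\) is birational to \(A=V/\Lambda\). By Lemma~\ref{lem:reduction} and Theorem~\ref{thm:arrangements}, we can identify \(V\) with \(\C^2\) so that the curves \(E_j\) lift to \(\mA\in\{\mE,\mG\}\). Then \(\Lambda\) has finite index in \(\Lambda_{\mA}\), and \(Y\cong U_{\mA}/\Lambda\). By Lemma~\ref{lem:aut}, \(\Lambda\) has finite index in \(\Aut(\mA)\).

Suppose next that \(Y\) is birational to a bielliptic surface \(V/G\). Here \(G\) is a torsion-free group of affine maps, and its translations form a lattice \(\Lambda\) of finite index. Put \(A=V/\Lambda\). The birational map \(Y\to V/G\) is a morphism, since \(V/G\) is the minimal model. The fibre product \(Y'=Y\times_{V/G}A\) is a connected finite unramified cover of \(Y\). So it is a ball quotient birational to \(A\), and \(Y'\cong U_{\mA}/\Lambda\) by the first case.

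The union of the curves \(E_j\) is the closure of the complement of the image of \(Y'\to A\). It is therefore invariant under \(G/\Lambda\). Hence \(G\subset\Aut(\mA)\), the index is finite, and \(Y\cong U_{\mA}/G\).
\end{proof}

\begin{proof}[Proof of \textup{(ii)}]
The lattices \(\Lambda_{\mE}\) and \(\Lambda_{\mG}\) are commensurable with \(\Z[\zeta]^2\) and \(\Z[i]^2\), and the curves \(\C/\Z[\zeta]\) and \(\C/\Z[i]\) are not isogenous. So by (i), the two surfaces of Theorem~\ref{thm:examples} have the form \(U_{\mE}/\Lambda_1\) and \(U_{\mG}/\Lambda_2\). In particular, the universal cover of each \(U_{\mA}\) is \(\B^2\).

Let \(G\subset\Aut(\mA)\) be torsion-free and of finite index. By Lemma~\ref{lem:aut}, it acts freely, properly discontinuously and cocompactly on \(\C^2\). Hence it acts freely and properly discontinuously on \(U_{\mA}\), and \(U_{\mA}/G=\B^2/\Gamma\) for a torsion-free discrete group \(\Gamma\). Since \(G\) is commensurable with \(\Lambda_1\) or \(\Lambda_2\), the group \(\Gamma\) is commensurable with the lattice of the corresponding example. So \(\Gamma\) is an arithmetic lattice.

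The surface \(U_{\mA}/G\) is Zariski open in a blow-up of \(\C^2/G\). By Borel's extension theorem \cite{borel}, this algebraic structure agrees with the one it has as a ball quotient. Finally, \(\C^2/G\) is a free quotient of an abelian surface by a finite group. It is abelian if \(G\) consists of translations, and bielliptic otherwise.
\end{proof}

\begin{proof}[Proof of \textup{(iii)}]
An isomorphism \(U_{\mA}/G\to U_{\mA'}/G'\) is algebraic, again by \cite{borel}. It induces an isomorphism of the minimal models, which lifts to an affine map of \(\C^2\) conjugating \(G\) to \(G'\). The union of the lines of \(\mA\) is the closure of the complement of the image of \(U_{\mA}\to\C^2\), and likewise for \(\mA'\). So the affine map takes \(\mA\) to \(\mA'\). The arrangements \(\mE\) and \(\mG\) have different numbers of directions. Hence \(\mA=\mA'\), and the map lies in \(\Aut(\mA)\).
\end{proof}

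\section{Proofs of Corollary~\ref{cor:arithmetic} and Corollary~\ref{cor:surfaces}}\label{sec:corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:arithmetic}]
By Theorem~\ref{thm:main}(i), \(\B^2/\Gamma\cong U_{\mA}/G\). We saw in the proof of part (ii) that \(\Gamma\) is then commensurable, up to conjugation, with the lattice of one of the two surfaces of Theorem~\ref{thm:examples}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:surfaces}]
Birational abelian surfaces are isomorphic. So by Theorem~\ref{thm:main}, the abelian surfaces birational to ball quotients are exactly the tori \(\C^2/\Lambda\) with \(\Lambda\) of finite index in \(\Lambda_{\mE}\) or \(\Lambda_{\mG}\). These are the surfaces admitting an isogeny to \(\C^2/\Lambda_{\mE}\) or to \(\C^2/\Lambda_{\mG}\). By Lemma~\ref{lem:aut}, those two tori are isogenous to \((\C/\Z[\zeta])^2\) and \((\C/\Z[i])^2\).
\end{proof}

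\subsection{Remarks}

\begin{remark}
Corollary~\ref{cor:equality}(ii) says that the lines through each vertex form a Dunkl system with equal weights, in the sense of Couwenberg, Heckman and Looijenga \cite{chl}. De~Borbon and Panov \cite{dbp-dunkl} showed that the Dunkl connection of four generic lines in \(\C^2\) preserves no Hermitian form. Proposition~\ref{prop:log} was suggested by looking for an obstruction of this kind at small weights. Its proof does not use connections.
\end{remark}

\begin{remark}
Our results do not cover ball quotients birational to K3, Enriques, rational or ruled surfaces, nor lattices with torsion. We have also not classified all the arrangements with \(\sum_pm_p(m_p-4)=0\). Propositions~\ref{prop:sos} and~\ref{prop:log} apply to them, but their multiplicities need not all equal \(4\).
\end{remark}

\appendix
\section{The two minimal examples and their covers}\label{app:table}

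Table~\ref{tab:minimal} describes the surfaces \(U_{\mA}/\Lambda_{\mA}\). Its entries are read off from the equations of \(\mE\) and \(\mG\). By Theorem~\ref{thm:main}, every ball quotient birational to an abelian surface is a finite unramified abelian cover of one of these two surfaces.

\begin{table}[ht]
\centering
\begin{tabular}{l c c}
\toprule
 & \(\mE\) & \(\mG\) \\
\midrule
Field & \(\Q(\sqrt{-3})\) & \(\Q(\sqrt{-1})\) \\
Direction vectors & tetrahedron & octahedron \\
Cross-ratio at a vertex & equianharmonic & harmonic \\
Vertices modulo \(\Lambda_{\mA}\) & \((0,0)\) & \((0,0),\ (\frac12,\frac12),\ (\frac12,\frac i2)\) \\
Euler number & \(1\) & \(3\) \\
Number of cusps & \(4\) & \(6\) \\
Self-intersection of a boundary curve & \(-1\) & \(-2\) \\
\bottomrule
\end{tabular}
\caption{The ball quotients \(U_{\mA}/\Lambda_{\mA}\).}
\label{tab:minimal}
\end{table}

For a sublattice \(\Lambda\subset\Lambda_{\mA}\) of finite index, the Euler number is multiplied by \([\Lambda_{\mA}:\Lambda]\). The number of cusps becomes \(\sum_\phi[\phi(\Lambda_{\mA}):\phi(\Lambda)]\), where \(\phi\) runs over the four or six linear forms defining \(\mA\).

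\end{document}
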